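\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\Rea}{\mathbb{R}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\Rat}{\mathbb{Q}}
\newcommand{\Met}{\mathcal{M}}
\newcommand{\Banach}{\mathcal{B}}
\newcommand{\Corr}{\mathcal{C}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The uniform distance and distance zero]{Reducing the uniform distance to the Gromov-Hausdorff distance, and distance zero to isometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the uniform distance between separable Banach spaces is Borel-isometrically reducible to the Gromov-Hausdorff distance. It therefore has the same complexity as the Gromov-Hausdorff, Banach-Mazur, Kadets, Lipschitz, Hausdorff-Lipschitz and net distances, which settles a problem of C\'uth, Doucha and Kurka.

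The same construction shows that, for each of these distances, being at distance zero is Borel bi-reducible with the universal orbit equivalence relation. This answers a question of Ben Yaacov, Doucha, Nies and Tsankov.
\end{abstract}
\maketitle

\section*{Introduction}

A distance on a class of metric or Banach spaces poses two classification problems: to decide when two spaces are close, and to decide when they are at distance zero. C\'uth, Doucha and Kurka \cite{CDK1,CDK2} compared such problems by means of \emph{Borel-uniformly continuous reductions}, that is, Borel maps which preserve and reflect smallness of distances in a uniform way. The main theorem of \cite{CDK2} says that six classical distances are reducible to each other, and that all of them are reducible to a seventh one, the uniform distance of Dutrieux and Kalton \cite{DuKa}. The exact position of the uniform distance was left open \cite[Section 5]{CDK2}.

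We determine this position, and we identify the complexity of distance zero for all seven distances.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item The {\bf uniform distance} on separable Banach spaces is Borel-uniformly continuous bi-reducible with the {\bf Gromov-Hausdorff}, {\bf Lipschitz} and {\bf Hausdorff-Lipschitz} distances on Polish metric spaces, and with the {\bf Banach-Mazur}, {\bf Kadets}, {\bf Lipschitz}, {\bf net} and {\bf Gromov-Hausdorff} distances on separable Banach spaces.
\item For each of these distances $\rho$, the relation $\rho(x,y)=0$ is Borel bi-reducible with {\bf isometry} of Polish metric spaces, and hence with the universal orbit equivalence relation.
\end{enumerate}
\end{thm}

The new reductions needed for Theorem~\ref{thm:main} preserve distances exactly.

\begin{thm}\label{thm:exact}
Let $\rho$ be either the uniform distance on separable Banach spaces or the Gromov-Hausdorff distance on Polish metric spaces. There is a Borel assignment $x\mapsto M(x)$ of Polish metric spaces such that
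\[
\rho_{GH}(M(x),M(y))=\rho(x,y)\quad\text{for all }x,y,
\]
and $M(x)$ is isometric to $M(y)$ if and only if $\rho(x,y)=0$.
\end{thm}

For instance, Theorem~\ref{thm:main} and Melleray's theorem \cite{Mel} give a Borel way of replacing each separable Banach space by another one so that two spaces are almost isometric exactly when their replacements are linearly isometric.

\medskip
Ben Yaacov, Doucha, Nies and Tsankov asked whether Gromov-Hausdorff distance zero is Borel reducible to an orbit equivalence relation \cite[Question 8.6]{BDNT}. The question is repeated in \cite{CDK1} and \cite{Kur}. Two consequences of a positive answer were known: the classes of this relation are Borel \cite[Corollary 8.3]{BDNT}, and $E_1$ is not reducible to it \cite{CDK1}. The closest later result known to us is due to Kurka \cite{Kur}, who reduced a large class of orbit pseudometrics to the Gromov-Hausdorff distance. His theorem requires a presentation of the distance by a Polish group action, which the definition of the uniform distance does not supply.

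Our proof describes a space by a labelled tree, in such a way that a uniform homeomorphism becomes an alternating simulation in the sense of \cite{AHKV}. Mutual simulation alone is too weak for us, as relations of this kind can be complete analytic \cite{LR}. However, a uniform homeomorphism of Banach spaces can be rescaled, and this matches \emph{every} node of one tree with a node of the other, using a different rescaling for each node. Passing to lattice polynomials in the nodes allows us to combine these unrelated matchings into one map. It also allows us to improve an approximate map by a small perturbation, and so to obtain an isometry in the limit.

Some of the tools have well-known precursors. The use of meets is related to the rank-saturated trees of \cite{FFH}. We use a Fra\"\i ss\'e limit of Urysohn type and an approximate back-and-forth argument. The coding by blocks of rapidly growing size follows an idea used in \cite{CDK2,Kur}.

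Section~\ref{sec:prelim} contains definitions and the results we quote. Section~\ref{sec:trees} turns labelled trees into metric spaces, and Section~\ref{sec:appl} deduces Theorems~\ref{thm:main} and~\ref{thm:exact}. Section~\ref{sec:remarks} records the resulting picture and what remains open.

\section{Preliminaries and basic results}\label{sec:prelim}

We put $\Nat=\{0,1,2,\dots\}$ and $\log^+t=\log\max\{1,t\}$. Pseudometrics may take the value $\infty$.

\subsection{Codings and distances}
We use the codings of \cite{CDK2}. The space $\Met\subseteq\Rea^{\Nat\times\Nat}$ consists of all metrics on $\Nat$, and each of them codes its completion. Let $V$ be the countable $\Rat$-vector space of finitely supported rational sequences. The space $\Banach\subseteq\Rea^V$ consists of the restrictions to $V$ of norms on $c_{00}$, and $\nu\in\Banach$ codes the completion $X_\nu$ of $(V,\nu)$. As in \cite{CDK2}, only infinite metric spaces and infinite-dimensional Banach spaces are considered.

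A \emph{correspondence} between metric spaces $M$ and $N$ is a relation $\Corr\subseteq M\times N$ which projects onto both factors. Its \emph{distortion} is the supremum of $|d_M(x,x')-d_N(y,y')|$ over $x\,\Corr\,y$ and $x'\,\Corr\,y'$. The Gromov-Hausdorff distance $\rho_{GH}(M,N)$ is half the infimum of the distortions of correspondences. It does not change when we pass to dense subsets.

For a uniformly continuous map $\varphi$ between Banach spaces, $\Lip_\infty\varphi$ is the infimum of those $L>0$ for which there is $C$ with $\|\varphi x-\varphi y\|\le L\|x-y\|+C$ for all $x,y$. The \emph{uniform distance} $\rho_U(X,Y)$ is the infimum of
\[
\log\big(\Lip_\infty\varphi\cdot\Lip_\infty\varphi^{-1}\big)
\]
over all uniform homeomorphisms $\varphi\colon X\to Y$. The other distances in Theorem~\ref{thm:main} are defined in \cite{CDK2}, and enter only through Theorem~\ref{thm:known} below.

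The following standard perturbation argument lets us assume that uniform homeomorphisms preserve $V$.

\begin{lemma}\label{lem:dense}
Let $\mu,\nu\in\Banach$ and $\rho_U(X_\mu,X_\nu)<2\delta$. There is a uniform homeomorphism $\varphi\colon X_\mu\to X_\nu$ with $\varphi(V)=V$, $\Lip_\infty\varphi<\exp\delta$ and $\Lip_\infty\varphi^{-1}<\exp\delta$.
\end{lemma}
\begin{proof}
Multiplying a suitable uniform homeomorphism by a scalar, we get $\varphi_0$ satisfying the two inequalities. Put $P=\varphi_0(V)$ and let $0<\eps<1$. By the contraction principle, any $h\colon X_\nu\to X_\nu$ with $\Lip(h-\id)\le\eps$ is a bijection, and $\Lip h,\Lip h^{-1}\le(1-\eps)^{-1}$. It suffices to find such an $h$ with $h(P)=V$, since then $h\circ\varphi_0$ works for small $\eps$.

Start with $h_0=\id$ and $F_0=\emptyset$. Suppose that $F_k\subseteq P$ is finite and $h_k(F_k)\subseteq V$. Put $\chi(z)=\min\{1,\dist(z,F_k)\}$, and choose $x\in P\setminus F_k$ and $y\in V$ with
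\[
\|y-h_k(x)\|\le 2^{-k-1}\eps\chi(x).
\]
For even $k$ we let $x$ be the first point of $P\setminus F_k$ in a fixed enumeration, and take $y$ close to $h_k(x)$. For odd $k$ we let $y$ be the first point of $V\setminus h_k(F_k)$, and take $x$ close to $h_k^{-1}(y)$, where $\chi$ is positive. Set $F_{k+1}=F_k\cup\{x\}$ and
\[
h_{k+1}(z)=h_k(z)+\frac{\chi(z)}{\chi(x)}\big(y-h_k(x)\big).
\]
The added term vanishes on $F_k$, and its supremum norm and Lipschitz constant are at most $2^{-k-1}\eps$. Hence $h=\lim h_k$ is as required.
\end{proof}

\subsection{Reductions}
Let $\rho$ and $\rho'$ be pseudometrics on standard Borel spaces. We write $\rho\le_{B,u}\rho'$ if there is a Borel map $f$ such that for every $\eps>0$ there is $\delta>0$ with
\[
\rho(x,y)<\delta\Rightarrow\rho'(fx,fy)<\eps,\qquad \rho'(fx,fy)<\delta\Rightarrow\rho(x,y)<\eps.
\]
Such an $f$ is a Borel reduction of the relation $E_\rho=\{(x,y):\rho(x,y)=0\}$ to $E_{\rho'}$. Bi-reducibility is denoted by $\sim_{B,u}$. Let $E_G$ be the universal orbit equivalence relation of Borel actions of Polish groups. We need the following results to pass from Theorem~\ref{thm:exact} to Theorem~\ref{thm:main}.

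\begin{thm}\label{thm:known}
\begin{enumerate}
\item[(a)] \cite[Theorem 1]{CDK2} The distances in Theorem~\ref{thm:main} other than $\rho_U$ are mutually bi-reducible, and $\rho_{GH}\le_{B,u}\rho_U$.
\item[(b)] \cite{Cle,GK} Isometry of Polish metric spaces is Borel bi-reducible with $E_G$.
\item[(c)] \cite{CDK1}, see also \cite[Section 1]{Kur}. The relation $E_G$ is Borel reducible to $E_{\rho_{GH}}$.
\end{enumerate}
\end{thm}

\subsection{Labelled trees}
Let $S_n=\Nat^n$ and $S=\bigcup_nS_n$. Coordinates are numbered from $0$, and $s|i$ is the initial segment of $s$ of length $i$. The map $\pi\colon S_{n+1}\to S_n$ deletes the last coordinate, and $s'$ is a \emph{child} of $s$ if $\pi s'=s$. A \emph{labelling} is an element of $\Rea^S$.

\begin{defin}
Let $a,b$ be labellings and $\delta\ge0$. A \emph{$\delta$-simulation of $a$ by $b$} is a relation $R\subseteq\bigcup_n(S_n\times S_n)$ such that, whenever $s,t\in S_n$ and $sRt$,
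\begin{itemize}
\item[(S1)] $a(s|i)\le b(t|i)+\delta$ for all $i\le n$;
\item[(S2)] if $n$ is even, then for each child $s'$ of $s$ there is a child $t'$ of $t$ with $s'Rt'$;
\item[(S3)] if $n$ is odd, then for each child $t'$ of $t$ there is a child $s'$ of $s$ with $s'Rt'$.
\end{itemize}
For $s,t\in S_n$, let $\sigma_{ab}(s,t)\in[0,\infty]$ be the infimum of those $\delta$ for which $(s,t)$ belongs to a $\delta$-simulation of $a$ by $b$. Let $\Delta(a,b)\in[0,\infty]$ be the infimum of those $\delta$ for which, for every $n$, the relation
\[
\{(s,t)\in S_n\times S_n:\ \sigma_{ab}(s,t)\le\delta\text{ and }\sigma_{ba}(t,s)\le\delta\}
\]
projects onto both factors. Note that $\Delta(a,b)=\Delta(b,a)$.
\end{defin}

\section{Reduction from labelled trees to metric spaces}\label{sec:trees}

The whole of this section is taken up by the proof of the next theorem.

\begin{thm}\label{thm:trees}
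There is a continuous map $a\mapsto e_a$ from $\Rea^S$ to $\Met$ such that the following holds for all labellings $a,b$.
\begin{enumerate}
\item[(i)] $\rho_{GH}(e_a,e_b)\le\Delta(a,b)$.
\item[(ii)] If $\Delta(a,b)=0$, then the completions of $e_a$ and $e_b$ are isometric.
\item[(iii)] If $\rho_{GH}(e_a,e_b)<\delta$ and $\gamma\in\Nat^\Nat$, then there are $\alpha,\beta\in\Nat^\Nat$ such that $\alpha(n)=\gamma(n)$ for even $n$, $\beta(n)=\gamma(n)$ for odd $n$, and $a(\alpha|n)\le b(\beta|n)+\delta$ for all $n$.
\end{enumerate}
\end{thm}

We first extend simulations from nodes to lattice polynomials. Then we arrange the polynomials into a countable structure $U$, which does not depend on the labelling, and use it to define $e_a$. The quantities $\sigma_{ab}$ and $\Delta$ appear only in the verification, so their measurability plays no role.

\subsection{Lattice polynomials}
For $s\in S_n$, let $[s]\colon\Rea^{S_n}\to\Rea$ be the evaluation $h\mapsto h(s)$. Let $L_n$ be the smallest set of functions on $\Rea^{S_n}$ which contains $[s]+c$ for all $s\in S_n$ and $c\in\Rat$, and is closed under the pointwise maximum $\vee$ and minimum $\wedge$. It is countable and closed under adding rational constants. Every $p\in L_n$ is nondecreasing, satisfies $p(h+c)=p(h)+c$ for $c\in\Rea$, and depends only on a finite nonempty set of coordinates. Any such set is called a \emph{support} of $p$.

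A map $j\colon S_n\to S_k$ induces $j_*\colon L_n\to L_k$ by $(j_*p)(h)=p(h\circ j)$. This map preserves the order, $\vee$, $\wedge$ and addition of constants. For $p\in L_n$ and $p'\in L_{n+1}$ we write
\[
p\to p'\quad\text{if}\quad
\begin{cases}\pi_*p'\le p&\text{and $n$ is even, or}\\ \pi_*p'\ge p&\text{and $n$ is odd.}\end{cases}
\]

Fix labellings $a,b$. Call a pair $(g,h)$ of elements of $\Rea^{S_n}$ \emph{$ab$-admissible} if $g(s)-h(t)\le\sigma_{ab}(s,t)$ for all $s,t\in S_n$. For $p,q\in L_n$ put
\begin{align*}
\Sigma_{ab}(p,q)&=\sup\{p(g)-q(h):(g,h)\text{ is $ab$-admissible}\}\in(-\infty,\infty],\\
D(p,q)&=\max\{\Sigma_{ab}(p,q),\Sigma_{ba}(q,p)\}.
\end{align*}
The supremum is unchanged if admissibility is required only for $s$ in a support of $p$ and $t$ in a support of $q$. Indeed, $\sigma_{ab}\ge0$, so outside the supports we may make $g$ a very negative constant and $h$ a very large one.

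The function $\Sigma=\Sigma_{ab}$ is nondecreasing in $p$ and nonincreasing in $q$. Directly from its definition, for $\diamond\in\{\vee,\wedge\}$ and $c,c'\in\Rat$,
\begin{equation}\label{eq:lattice}
\begin{split}
\Sigma(p_1\diamond p_2,q_1\diamond q_2)&\le\max\{\Sigma(p_1,q_1),\Sigma(p_2,q_2)\},\\
\Sigma(p+c,q+c')&=\Sigma(p,q)+c-c'.
\end{split}
\end{equation}

\begin{lemma}\label{lem:step}
Suppose that $\Delta(a,b)<\delta$.
\begin{enumerate}
\item[(a)] For every $p\in L_n$ there is $q\in L_n$ with $D(p,q)<\delta$. For $p=[\emptyset]\in L_0$ we may take $q=[\emptyset]$.
\item[(b)] If $p,q\in L_n$, $D(p,q)<\delta$ and $p\to p'$, then there is $q'$ with $q\to q'$ and $D(p',q')<\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) There are $\delta'<\delta$ and $j\colon S_n\to S_n$ such that $\sigma_{ab}(s,js)\le\delta'$ and $\sigma_{ba}(js,s)\le\delta'$ for all $s$. Put $q=j_*p$. If $(g,h)$ is $ab$-admissible, then $g\le h\circ j+\delta'$, so $p(g)\le q(h)+\delta'$. If $(h,g)$ is $ba$-admissible, then $h\circ j\le g+\delta'$, so $q(h)\le p(g)+\delta'$.

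(b) Let $A$ be a support of $p'$, so that $\pi A$ is a support of $\pi_*p'$. Take $\eps>0$ with $D(p,q)+\eps<\delta$. By (a), there is $q_2\in L_{n+1}$ with $D(p',q_2)<\delta$.

\emph{Case 1: $n$ is even.} By (S2), for $s'\in A$ and $t\in S_n$ there is a child $r(s',t)$ of $t$ with
\[
\sigma_{ab}(s',r(s',t))\le\sigma_{ab}(\pi s',t)+\eps.
\]
Define $q_1\in L_{n+1}$ by $q_1(h')=q(h)$, where $h(t)=\max_{s'\in A}h'(r(s',t))$. Then $\pi_*q_1=q$.

Let $(g',h')$ be $ab$-admissible, let $h$ be as above, and put
\[
g(s)=\max\{g'(s'):s'\in A,\ \pi s'=s\}-\eps,\qquad s\in\pi A.
\]
Then $g(s)-h(t)\le\sigma_{ab}(s,t)$ for $s\in\pi A$ and all $t$, and $g'\le g\circ\pi+\eps$ on $A$. Therefore
\[
p'(g')\le(\pi_*p')(g)+\eps\le q(h)+\Sigma_{ab}(\pi_*p',q)+\eps\le q_1(h')+\Sigma_{ab}(p,q)+\eps.
\]
Thus $\Sigma_{ab}(p',q_1)<\delta$. Put $q'=q_1\wedge q_2$. We have $\pi_*q'\le q$. By \eqref{eq:lattice}, $\Sigma_{ab}(p',q')<\delta$. Finally, $\Sigma_{ba}(q',p')\le\Sigma_{ba}(q_2,p')<\delta$.

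\emph{Case 2: $n$ is odd.} By (S3) for simulations of $b$ by $a$, there are children $r(s',t)$ of $t$ with $\sigma_{ba}(r(s',t),s')\le\sigma_{ba}(t,\pi s')+\eps$. Put $q_1(h')=q(h)$, where now $h(t)=\min_{s'\in A}h'(r(s',t))$. Again $\pi_*q_1=q$. For a $ba$-admissible pair $(h',g')$ and $s\in\pi A$, let $g(s)=\min\{g'(s'):s'\in A,\ \pi s'=s\}+\eps$. Then $h(t)-g(s)\le\sigma_{ba}(t,s)$, and so
\[
q_1(h')\le(\pi_*p')(g)+\Sigma_{ba}(q,\pi_*p')\le p'(g')+\eps+\Sigma_{ba}(q,p).
\]
Thus $\Sigma_{ba}(q_1,p')<\delta$. For $q'=q_1\vee q_2$ we get $\pi_*q'\ge q$, $\Sigma_{ba}(q',p')<\delta$ and $\Sigma_{ab}(p',q')\le\Sigma_{ab}(p',q_2)<\delta$.
\end{proof}

Next we choose the functions at which polynomials will be evaluated. A \emph{test} is a function on some $\Rea^{k+1}$ of the form
\[
\theta(x_0,\dots,x_k)=\max_{c\in C}\min_{i\le k}(x_i-c_i),
\]
where $C\subseteq\Rat^{k+1}$ is finite and nonempty. Fix a sequence $(\theta_n)$ in which every test occurs infinitely often and $\theta_n$ has $k_n+1$ variables, with $k_n\le n$. Define $a_n\in\Rea^{S_n}$ by
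\[
a_n(s)=\theta_n\big(a(s|0),\dots,a(s|k_n)\big),
\]
and define $b_n$ in the same way. By (S1), $(a_n,b_n)$ is $ab$-admissible and $(b_n,a_n)$ is $ba$-admissible. Hence
\begin{equation}\label{eq:test}
|p(a_n)-q(b_n)|\le D(p,q),\qquad p,q\in L_n.
\end{equation}

\subsection{A universal system}

\begin{defin}
A \emph{system} is a countable set $P$ divided into possibly empty levels $P_n$, $n\in\Nat$, together with a metric $d$ on each level with values in $\Rat\cup\{\infty\}$, $1$-Lipschitz maps $\pi\colon P_{n+1}\to P_n$, and maps $\tau\colon P_n\to L_n$ such that
\begin{itemize}
\item[(T0)] $\tau u=[\emptyset]$ for $u\in P_0$;
\item[(T1)] $\tau u\le\tau v+d(u,v)$ for $u,v\in P_n$;
\item[(T2)] $\tau\pi u\to\tau u$ for $u\in P_{n+1}$.
\end{itemize}
A \emph{subsystem} is a subset closed under $\pi$, with the inherited structure.
\end{defin}

There are countably many finite systems up to isomorphism. Two finite systems $P,P'$ which intersect in a common subsystem $Q$ can be amalgamated. For $u\in P_n$ and $v\in P'_n$ we put $d(u,v)=\min_{w\in Q_n}(d(u,w)+d(w,v))$, where $\min\emptyset=\infty$. The triangle inequality shows that $\pi$ remains $1$-Lipschitz and that (T1) still holds. So Fra\"\i ss\'e's construction gives a system $U$ with the following property.
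\begin{itemize}
\item[(E)] If $Q$ is a subsystem both of $U$ and of a finite system $P$, then the identity on $Q$ extends to an embedding of $P$ into $U$ preserving levels, $d$, $\pi$ and $\tau$.
\end{itemize}
We fix such a $U$. By (E), all its levels are nonempty, and each $u\in U_n$ is at distance $\infty$ from some point of $U_n$. Also, if $\tau u\to p'$, then there is $u'$ with $\pi u'=u$ and $\tau u'=p'$.

For a labelling $a$ define
\[
\lambda_a(u)=\max\big\{-n,\min\{n,(\tau u)(a_n)\}\big\},\qquad u\in U_n.
\]
By (T1), $\lambda_a$ is $1$-Lipschitz on each level. Hence $\lambda_a$ and $\pi$ extend to $\overline U$, the union of the completions of the levels.

A map between subsets of $\overline U$ is called \emph{structural} if it preserves levels, $d$ and $\pi$. It need not preserve $\tau$. Given labellings $a,b$, a \emph{$\delta$-map} is a structural map $f$ from a finite subsystem $P\subseteq U$ into $U$ such that $D(\tau u,\tau fu)<\delta$ for all $u\in P$. By \eqref{eq:test}, it satisfies
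\begin{equation}\label{eq:label}
|\lambda_a(u)-\lambda_b(fu)|<\delta,\qquad u\in P.
\end{equation}

\begin{lemma}\label{lem:extend}
If $\Delta(a,b)<\delta$, then every $\delta$-map extends to a $\delta$-map whose domain and range contain a given finite subset of $U$.
\end{lemma}
\begin{proof}
The inverse of a $\delta$-map is a $\delta$-map for the pair $b,a$. So it is enough to add to the domain $P$ of $f$ one point $u\in U_n\setminus P$, where $n=0$ or $\pi u\in P$. Lemma~\ref{lem:step} gives $q\in L_n$ with $D(\tau u,q)<\delta$, such that $q=[\emptyset]$ if $n=0$, and $\tau f\pi u\to q$ otherwise. With $w$ ranging over the points of $P_n$ at finite distance from $u$, put
\[
\tilde q=\Big(q\wedge\bigwedge_w\big(\tau fw+d(u,w)\big)\Big)\vee\bigvee_w\big(\tau fw-d(u,w)\big).
\]
If there is no such $w$, this means $\tilde q=q$. By (T1), the same expression with $\tau u$ and $\tau w$ in place of $q$ and $\tau fw$ equals $\tau u$. So \eqref{eq:lattice} gives $D(\tau u,\tilde q)<\delta$.

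Adjoin to $f(P)$ a new point $v$ so that the resulting set is a structural copy of $P\cup\{u\}$, and set $\tau v=\tilde q$. We check that this is a system. If $n=0$, then $\tilde q=[\emptyset]$, so (T0) holds. Since
\[
\tau fw-d(u,w)\le\tau fw'+d(u,w')
\]
for all $w,w'$, we have $|\tilde q-\tau fw|\le d(u,w)$, which is (T1). Now let $n\geq1$. If $n-1$ is even, then $\pi_*q\le\tau f\pi u$ and
\[
\pi_*\big(\tau fw-d(u,w)\big)\le\tau f\pi w-d(\pi u,\pi w)\le\tau f\pi u,
\]
so $\pi_*\tilde q\le\tau f\pi u$. If $n-1$ is odd, then $\pi_*q\ge\tau f\pi u$ and
\[
\pi_*\big(\tau fw+d(u,w)\big)\ge\tau f\pi w+d(\pi u,\pi w)\ge\tau f\pi u,
\]
so $\pi_*\tilde q\ge\tau f\pi u$. This proves (T2). By (E) we may take $v\in U$, and we put $fu=v$.
\end{proof}

\begin{lemma}\label{lem:improve}
Let $\Delta(a,b)=0$, let $\delta,\delta'>0$ be rational, and let $f\colon P\to U$ be a $\delta$-map. There is a $\delta'$-map $f'\colon P\to U$ with $d(fu,f'u)\le\delta$ for all $u\in P$.
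\end{lemma}
\begin{proof}
Applying Lemma~\ref{lem:extend} to the empty map, we obtain a $\delta'$-map $f_0\colon P\to U$. It may be far from $f$, so we put
\[
q_u=\big(\tau f_0u\wedge(\tau fu+\delta)\big)\vee(\tau fu-\delta),\qquad u\in P.
\]
By monotonicity and \eqref{eq:lattice},
\begin{align*}
\Sigma_{ab}(\tau u,q_u)&\le\max\{\Sigma_{ab}(\tau u,\tau f_0u),\ \Sigma_{ab}(\tau u,\tau fu)-\delta\}<\delta',\\
\Sigma_{ba}(q_u,\tau u)&\le\max\{\Sigma_{ba}(\tau f_0u,\tau u),\ \Sigma_{ba}(\tau fu,\tau u)-\delta\}<\delta'.
\end{align*}
Conditions (T1) and (T2) are preserved by $\vee$, $\wedge$ and addition of a constant. So the assignment $u\mapsto q_u$ satisfies them on $P$, and it clearly satisfies (T0).

Adjoin to $f(P)$ a disjoint structural copy $\{u^*:u\in P\}$ of $P$. Put $\tau u^*=q_u$, and put $d(fu,v^*)=d(u,v)+\delta$ for $u,v$ on the same level. As $|q_v-\tau fv|\le\delta$, this is a system. By (E) we may take the points $u^*$ in $U$, and $f'u=u^*$ works.
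\end{proof}

\begin{prop}\label{prop:auto}
If $\Delta(a,b)<\delta$, there is a structural bijection $f$ of $U$ with $|\lambda_a-\lambda_b\circ f|\le\delta$. If $\Delta(a,b)=0$, there is a structural bijection $f$ of $\overline U$ with $\lambda_a=\lambda_b\circ f$.
\end{prop}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:extend} and \eqref{eq:label} by back-and-forth. For the second, enumerate $U$ and alternate Lemmas~\ref{lem:improve} and~\ref{lem:extend}. We get $2^{-k}$-maps $f_k$ with increasing domains such that the domain and range of $f_k$ contain the first $k$ points of $U$, and $d(f_ku,f_{k+1}u)\le2^{-k}$ on the domain of $f_k$.

The pointwise limit $f\colon U\to\overline U$ is structural, and $\lambda_a=\lambda_b\circ f$ by \eqref{eq:label}. Every point in the range of $f_k$ is within $2^{1-k}$ of the range of $f$. So $f$ has dense range and extends to the required bijection of $\overline U$.
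\end{proof}

\subsection{The metric spaces}
For $m,n\in\Nat$ put $K_{m,n}=100^{2^m3^n}$. These are distinct powers of $100$, and $K_{m,n}\ge100^{m+n+1}$. Let $Z$ be the disjoint union of the \emph{blocks}
\[
Z_{m,n}=(\{m\}\times U_n)\cup\{*_{m,n}\}.
\]
We call $K_{m,n}$ the \emph{scale} of $Z_{m,n}$ and order the blocks by their scales. Inside $Z_{m,n}$ define
\begin{align*}
e_a\big((m,u),(m,v)\big)&=K_{m,n}\min\{1,d(u,v)\},\\
e_a\big((m,u),*_{m,n}\big)&=2K_{m,n}+2\lambda_a(u).
\end{align*}
If $x\in Z_{m,n}$ and $y$ lies in a lower block, put $e_a(x,y)=3K_{m,n}-\kappa(x,y)$. Here
\[
\kappa\big((m,u),(m,v)\big)=K_{m,n-1}\max\{0,1-d(\pi u,v)\},\qquad u\in U_n,\ v\in U_{n-1},
\]
and $\kappa=0$ for all other pairs. Writing $K=K_{m,n}$, the distances from $*_{m,n}$ to the other points of its block lie in $[1.99K,2.01K]$. The distances from $Z_{m,n}$ to lower blocks lie in $[2.99K,3K]$. The distances among points of lower blocks are at most $0.03K$.

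Let us check the triangle inequality. Inside a block it follows from
\[
2|\lambda_a(u)-\lambda_a(v)|\le\min\{4n,2d(u,v)\}\le K\min\{1,d(u,v)\}.
\]
For a triangle meeting several blocks, the highest being $Z_{m,n}$, the bounds above leave only the inequalities
\[
|\kappa(x,y)-\kappa(x',y)|\le e_a(x,x'),\qquad|\kappa(x,y)-\kappa(x,y')|\le e_a(y,y'),
\]
where $x,x'\in Z_{m,n}$ and $y,y'$ lie in lower blocks. They are trivial if $n=0$. For $x,x'\in\{m\}\times U_n$ the first holds because $\pi$ is $1$-Lipschitz. For $y,y'\in\{m\}\times U_{n-1}$ the second holds by the triangle inequality for $d$. In all remaining cases, either the left side is zero or the right side is at least $K_{m,n-1}$, which bounds the left side.

Enumerating $Z$ once and for all, we regard $e_a$ as an element of $\Met$. Each distance is a continuous function of finitely many values of $a$, so $a\mapsto e_a$ is continuous. The completion of $e_a$ is given by the same formulas with $\overline U$ in place of $U$.

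\begin{proof}[Proof of Theorem~\ref{thm:trees}]
A structural bijection $f$ induces the bijection $(m,u)\mapsto(m,fu)$, $*_{m,n}\mapsto*_{m,n}$. Its distortion with respect to $e_a$ and $e_b$ is $2\sup|\lambda_a-\lambda_b\circ f|$. So (i) and (ii) follow from Proposition~\ref{prop:auto}.

We prove (iii) in four steps. Choose $\eps\in(0,1/10)$ and a correspondence $\Corr$ between $(Z,e_a)$ and $(Z,e_b)$ with distortion at most $2(\delta-3\eps)$. Fix $m$ so large that the numbers $\eps_n=2\delta/K_{m,n}$ satisfy $\sum_n\eps_n<\eps$.

\medskip
\emph{Step 1: $\Corr$ respects the high blocks.} Consider a block of scale $K\ge K_{m,0}$. The distortion of $\Corr$ is less than $K/10$. Every point of the block has some point at a distance in $[1.99K,2.01K]$, whereas distances from a point of a lower block avoid $(0.03K,2.99K)$. So no point of the block is related, in either direction, to a point of a lower block. This applies to all blocks of scale at least $K_{m,0}$, so each of them is related only to itself.

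Next, every point of $\{m\}\times U_n$ has some point at distance exactly $K_{m,n}$, while all nonzero distances from $*_{m,n}$ are at least $1.99K_{m,n}$. Hence $*_{m,n}$ is related only to itself.

Write $u\sim v$ if $(m,u)\,\Corr\,(m,v)$. We have shown that $\sim$ is a correspondence on each $U_n$. Comparing distances to $*_{m,n}$ gives
\begin{equation}\label{eq:D1}
u\sim v\ \Rightarrow\ |\lambda_a(u)-\lambda_b(v)|\le\delta-3\eps.
\end{equation}
If $u\sim v$ in $U_n$ and $u'\sim v'$ in $U_{n+1}$, then comparing the values of $\kappa$ gives
\begin{equation}\label{eq:D2}
\pi u'=u\ \Rightarrow\ d(\pi v',v)\le\eps_n,\qquad \pi v'=v\ \Rightarrow\ d(\pi u',u)\le\eps_n.
\end{equation}

\medskip
\emph{Step 2: two sequences of polynomials.} Let $j_n\colon S_n\to S_{n+1}$ append the coordinate $\gamma(n)$. Since $\pi\circ j_n=\id$, we have $p\to(j_n)_*p$ for every $p\in L_n$. We choose $u_n\sim v_n$ in $U_n$ recursively, starting from any related pair in $U_0$, and write $p_n=\tau u_n$, $q_n=\tau v_n$.

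For even $n$, take $u_{n+1}$ with $\pi u_{n+1}=u_n$ and $\tau u_{n+1}=(j_n)_*p_n$, and then any $v_{n+1}$ with $u_{n+1}\sim v_{n+1}$. For odd $n$, choose $v_{n+1}$ first in the same manner, and then $u_{n+1}$. By \eqref{eq:D2}, (T1) and (T2),
\begin{equation}\label{eq:moves}
\begin{aligned}
p_{n+1}&=(j_n)_*p_n,&\pi_*q_{n+1}&\le q_n+\eps_n&&\text{for even }n,\\
q_{n+1}&=(j_n)_*q_n,&\pi_*p_{n+1}&\ge p_n-\eps_n&&\text{for odd }n.
\end{aligned}
\end{equation}

\medskip
\emph{Step 3: two finitely branching trees.} Put $\eta_n=\sum_{i<n}\eps_i$. We find finite nonempty sets $A_n,B_n\subseteq S_n$ with $\pi A_{n+1}\subseteq A_n$ and $\pi B_{n+1}\subseteq B_n$, such that $A_{n+1}=j_nA_n$ for even $n$, $B_{n+1}=j_nB_n$ for odd $n$, and
\begin{equation}\label{eq:trees}
p_n(h)\ge\min_{A_n}h-\eta_n,\qquad q_n(h)\le\max_{B_n}h+\eta_n,\qquad h\in\Rea^{S_n}.
\end{equation}
By (T0), we may start with $A_0=B_0=\{\emptyset\}$.

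Let $n$ be even. The set $A_{n+1}=j_nA_n$ works by \eqref{eq:moves}. Take a support $F$ of $q_{n+1}$ containing $j_nB_n$, and put $B_{n+1}=F\cap\pi^{-1}(B_n)$. Given $h'\in\Rea^{S_{n+1}}$, let $h\in\Rea^{S_n}$ equal $\max_{B_{n+1}}h'$ on $B_n$ and $\max_Fh'$ elsewhere. Then $h'\le h\circ\pi$ on $F$, so
\[
q_{n+1}(h')\le(\pi_*q_{n+1})(h)\le q_n(h)+\eps_n\le\max_{B_{n+1}}h'+\eta_{n+1}.
\]
For odd $n$, put $B_{n+1}=j_nB_n$ and $A_{n+1}=F\cap\pi^{-1}(A_n)$, where $F\supseteq j_nA_n$ is a support of $p_{n+1}$. The same computation, with minima and reversed inequalities, gives \eqref{eq:trees}.

\medskip
\emph{Step 4: the branches.} Call $(s,t)\in A_k\times B_k$ \emph{good} if $a(s|i)\le b(t|i)+\delta$ for all $i\le k$. Suppose that for some $k$ there is no good pair. For $s\in A_k$ and $i\le k$, choose rationals $c^s_i\le a(s|i)$ so close to $a(s|i)$ that
\[
\min_{i\le k}\big(b(t|i)-c^s_i\big)<-\delta\qquad\text{for all }s\in A_k,\ t\in B_k.
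\]
Take $n>\max\{k,\delta\}$ such that $\theta_n$ is the test given by $C=\{c^s:s\in A_k\}$. Then $a_n\ge0$ on $A_n$ and $b_n<-\delta$ on $B_n$. By \eqref{eq:trees}, $p_n(a_n)\ge-\eps$ and $q_n(b_n)\le-\delta+\eps$. As $n>\delta$, we also have $\lambda_a(u_n)\ge-\eps$ and $\lambda_b(v_n)\le-\delta+\eps$. This contradicts \eqref{eq:D1}.

So the good pairs form an infinite, finitely branching tree. By K\"onig's lemma it has an infinite branch $(\alpha,\beta)$. Since $\alpha|n\in A_n$ and $\beta|n\in B_n$ for all $n$, these sequences agree with $\gamma$ where required.
\end{proof}

\section{Reductions from pseudometrics on \texorpdfstring{$\Met$ and $\Banach$}{M and B}}\label{sec:appl}

We specify a labelling by a countable family of real expressions in a variable $\alpha\in\Nat^\Nat$, each mentioning finitely many coordinates. Adding copies of the expression $0$, we list the family as $\ell_0,\ell_1,\dots$ so that $\ell_n$ mentions only coordinates below $n$, and we put $a(\alpha|n)=\ell_n(\alpha)$. The expressions below depend continuously on a parameter $x$, which is a metric or a norm, and the order of the list does not depend on $x$. We thus obtain a continuous map $x\mapsto a^x$.

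To prove Theorem~\ref{thm:exact} for a distance $\rho$, it is enough to establish
\begin{equation}\label{eq:goal}
\Delta(a^x,a^y)\le\rho(x,y)\le\rho_{GH}(e_{a^x},e_{a^y}).
\end{equation}
Indeed, all three quantities are then equal by Theorem~\ref{thm:trees}(i). By Theorem~\ref{thm:trees}(ii), the completion $M(x)$ of $e_{a^x}$ has the required properties.

\begin{proof}[Proof of Theorem~\ref{thm:exact} for $\rho_{GH}$]
For $x\in\Met$, use the expressions
\[
\pm\tfrac12\,x(\alpha(i),\alpha(j)),\qquad i,j\in\Nat.
\]
Let $\Corr$ be a correspondence between $(\Nat,x)$ and $(\Nat,y)$ with distortion at most $2\delta$. Relate two sequences of equal length if their coordinates are $\Corr$-related. This is a $\delta$-simulation of $a^x$ by $a^y$, its inverse is a $\delta$-simulation of $a^y$ by $a^x$, and it projects onto both factors. This proves the first inequality in \eqref{eq:goal}.

If $\rho_{GH}(e_{a^x},e_{a^y})<\delta$, apply Theorem~\ref{thm:trees}(iii) with $\gamma(n)=\lfloor n/2\rfloor$. Then $\{(\alpha(i),\beta(i)):i\in\Nat\}$ is a correspondence with distortion at most $2\delta$. This proves the second inequality.
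\end{proof}

For the uniform distance, the tree has additional coordinates which express the quantifiers in the definition of uniform continuity.

\begin{proof}[Proof of Theorem~\ref{thm:exact} for $\rho_U$]
Enumerate $V=\{v_0,v_1,\dots\}$ without repetitions. Let $I$ be the set of natural numbers congruent to $0$ or $1$ modulo $4$. In a finite or infinite sequence $\alpha$, a coordinate $i\in I$ is read as the vector $z_i(\alpha)=v_{\alpha(i)}$, and a coordinate $k\notin I$ as the positive integer $N_k(\alpha)=\alpha(k)+1$. For $\mu\in\Banach$, let $a^\mu$ be given by the expressions
\[
\pm2\log^+\mu\big(z_i(\alpha)-z_j(\alpha)\big),\qquad 2(-1)^k\log^+\Big(N_k(\alpha)\,\mu\big(z_i(\alpha)-z_j(\alpha)\big)\Big),
\]
where $i,j\in I$ and $k\notin I$.

\medskip
\emph{The first inequality in \eqref{eq:goal}.} Let $\rho_U(X_\mu,X_\nu)<2\delta$ and take $\varphi$ from Lemma~\ref{lem:dense}. There are $0<L<\exp\delta$ and $C>0$ such that $\varphi$ and $\varphi^{-1}$ both send points at distance $l$ to points at distance at most $Ll+C$.

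Fix $s\in S$, and let $N\ge1$ bound the finitely many numbers $N_k(s)$. Choose a rational $r>0$ with $NrC\le\exp\delta-L$, and put $\psi(x)=r\varphi(x/r)$. This is a uniform homeomorphism with $\psi(V)=V$, and it satisfies the same estimates with $rC$ in place of $C$. For $1\le N'\le N$ and $l\ge0$ we have
\[
N'(Ll+rC)\le LN'l+\exp\delta-L\le\exp\delta\cdot\max\{1,N'l\}.
\]
Applying this to $\psi$ and to $\psi^{-1}$, we get, for $x,y\in V$ and $1\le N'\le N$,
\begin{equation}\label{eq:old}
\big|\log^+\big(N'\mu(x-y)\big)-\log^+\big(N'\nu(\psi x-\psi y)\big)\big|\le\delta.
\end{equation}

Moreover, for every positive integer $N'$ there is a positive integer $N''$ such that, for all $x,y\in V$,
\begin{equation}\label{eq:new}
\begin{split}
\log^+\big(N'\mu(x-y)\big)&\le\log^+\big(N''\nu(\psi x-\psi y)\big),\\
\log^+\big(N'\nu(\psi x-\psi y)\big)&\le\log^+\big(N''\mu(x-y)\big).
\end{split}
\end{equation}
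To see this, choose $\eta>0$ such that $\psi$ and $\psi^{-1}$ send points at distance less than $\eta$ to points at distance at most $1/N'$, and take $N''\ge N'(L+rC/\eta)$.

For sequences $s',t'$ of equal length, write $s'Rt'$ if $z_i(t')=\psi(z_i(s'))$ for all their coordinates $i\in I$, and
\[
(-1)^k\log^+\big(N_k(s')\mu(x-y)\big)\le(-1)^k\log^+\big(N_k(t')\nu(\psi x-\psi y)\big)+\delta
\]
for all their coordinates $k\notin I$ and all $x,y\in V$. Then $R$ is a $2\delta$-simulation of $a^\mu$ by $a^\nu$. Condition (S1) follows from the definition of $R$ and from \eqref{eq:old} with $N'=1$. At levels in $I$, conditions (S2) and (S3) hold because $\psi(V)=V$. At the other levels they follow from the first and the second line of \eqref{eq:new}, respectively.

Let $t$ have the same length as $s$, with $z_i(t)=\psi(z_i(s))$ and $N_k(t)=N_k(s)$. By \eqref{eq:old}, $sRt$. The same construction with $\psi^{-1}$ gives a $2\delta$-simulation of $a^\nu$ by $a^\mu$ containing $(t,s)$. Since $s$ was arbitrary and the roles of $\mu$ and $\nu$ are symmetric, $\Delta(a^\mu,a^\nu)\le2\delta$.

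\medskip
\emph{The second inequality in \eqref{eq:goal}.} Let $\rho_{GH}(e_{a^\mu},e_{a^\nu})<2\delta$. Apply Theorem~\ref{thm:trees}(iii) with $\gamma(n)=\lfloor n/4\rfloor$, and put $x_i=z_i(\alpha)$ and $y_i=z_i(\beta)$ for $i\in I$. As $x_{4l}=y_{4l+1}=v_l$, both families exhaust $V$.

Let $N$ be a positive integer and $k=4N-2$. Then $N_k(\alpha)=N_{k+1}(\beta)=N$. The expressions with indices $k$ and $k+1$ give, for all $i,j\in I$,
\begin{align*}
\nu(y_i-y_j)\le1/N_k(\beta)&\ \Rightarrow\ \mu(x_i-x_j)\le(\exp\delta)/N,\\
\mu(x_i-x_j)\le1/N_{k+1}(\alpha)&\ \Rightarrow\ \nu(y_i-y_j)\le(\exp\delta)/N.
\end{align*}
So $x_i\mapsto y_i$ is a well-defined bijection of $(V,\mu)$ onto $(V,\nu)$, uniformly continuous in both directions. It extends to a uniform homeomorphism $\varphi\colon X_\mu\to X_\nu$. The remaining expressions and continuity give
\[
\big|\log^+\|x-y\|-\log^+\|\varphi x-\varphi y\|\big|\le\delta,\qquad x,y\in X_\mu.
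\]
Hence $\Lip_\infty\varphi$ and $\Lip_\infty\varphi^{-1}$ are at most $\exp\delta$, and $\rho_U(X_\mu,X_\nu)\le2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:exact} gives $\rho_U\le_{B,u}\rho_{GH}$, so (1) follows from Theorem~\ref{thm:known}(a). Consequently all the relations $E_\rho$ in (2) are Borel bi-reducible with $E_{\rho_{GH}}$. This relation is reducible to isometry by Theorem~\ref{thm:exact}, and isometry is reducible to it by Theorem~\ref{thm:known}(b) and (c).
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Let $\rho_{E_G}$ be the $\{0,1\}$-valued pseudometric whose zero set is $E_G$, and let $\rho_{univ}$ be the universal analytic pseudometric of \cite{CDK1}. The diagram in \cite[Section 5]{CDK2} now collapses to three degrees:
\[
\boxed{\rho_{E_G}}\quad<_{B,u}\quad\boxed{\rho_{GH}\sim_{B,u}\rho_{BM}\sim_{B,u}\dots\sim_{B,u}\rho_U}\quad<_{B,u}\quad\boxed{\rho_{univ}}
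\]
The first inequality is strict because a pseudometric reducible to a $\{0,1\}$-valued one cannot take arbitrarily small positive values. The second is strict because $E_{\rho_{univ}}$ has non-Borel classes, while relations reducible to $E_G$ do not. In particular, the set $\{\nu\in\Banach:\rho_U(X_\mu,X_\nu)=0\}$ is Borel for every $\mu\in\Banach$.

By composing reductions, $E_\rho$ is reducible to $E_G$ whenever $\rho\le_{B,u}\rho_{GH}$. This applies to all the orbit pseudometrics of \cite[Theorem 1.1]{Kur}.

Theorem~\ref{thm:exact} preserves large distances as well as small ones, but the reduction of $\rho_{GH}$ to $\rho_U$ in \cite{CDK2} controls only the small ones. We do not know whether it can also be made isometric. Nor do our results determine the complexity of uniform homeomorphism itself, that is, of the relation $\rho_U(X,Y)<\infty$ studied in \cite{GJS}.

\end{document}
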